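\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\HL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\tHomeo}{\widetilde{\Homeo}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Kdim}{\operatorname{Kdim}}
\newcommand{\Sign}{\operatorname{Sign}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rtop}{R^*_{\mathrm{top}}}
\newcommand{\dquot}{/\hspace{-3pt}/}
\newcommand{\rprod}{{\textstyle\prod'}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
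\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Tautological rings and actions of cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The generalized Miller-Morita-Mumford classes of a manifold bundle are constrained by the homotopy theory of the underlying fibration and by the family signature theorem. We prove that there are no further constraints, up to nilpotents and away from a discriminant, if the fiber is simply connected, formal, of dimension at least six and without odd rational cohomology. This holds for smooth and for topological bundles. The proof realizes algebraic solutions of the constraints by actions of cyclic groups of large prime order on the given manifold.

As applications, we determine the topological tautological ring of $\CP^n$ for $n\geq 3$, and we show that every non-zero rational characteristic class of topological block bundles with this fiber is non-zero on fiber bundles. In the smooth category, we show that the Krull dimension of the tautological ring of $\#^g S^{2k}\times S^{2k}$, $k\geq 2$, grows at least linearly in $g$, and that the Krull dimension for $\CP^n$ is of order $n^2$ for odd $n$ and equals $5$ for $n=3$.
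\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $\pi\colon E\to B$ be an oriented bundle whose fiber $M$ is a closed manifold of dimension $2n$. Each polynomial $c$ in the Euler class and the Pontryagin classes gives a tautological class
$$\kappa_c(\pi)=\pi_!\big(c(T_\pi E)\big)\in H^*(B;\QQ).$$
The definition applies to smooth and to topological bundles \cite{ERW}, and the universal classes generate the tautological rings
$$R^*(M)\subseteq H^*(B\Diff^+(M);\QQ),\qquad \Rtop(M)\subseteq H^*(B\Homeo^+(M);\QQ).$$

Berglund \cite{Berglund} showed how to compute the relations that hold already for $\tau_M$-fibrations, that is, for fibrations with fiber $M$ together with a vector bundle on the total space that extends $\tau_M$. Manifold bundles satisfy two more constraints: the Euler class of $T_\pi E$ is determined by the fibration, and the classes $\kappa_{\HL_i}$ of the Hirzebruch $L$-classes obey the family signature theorem. He found that these constraints suffice for spheres, but not for $\CP^2$, where there is an additional gauge theoretic relation due to Baraglia \cite{Baraglia}.

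This paper addresses the question of whether they suffice in higher dimensions. To exclude a relation one has to construct bundles, and the difficulty is to do so in arbitrarily high cohomological degree. Block bundles can be promoted to fiber bundles by the classical methods only in the pseudoisotopy stable range, and the existing lower bounds on the Krull dimension of $R^*(M)$ come from torus actions \cite{GGRW,RW,RW-stab}.

\emph{Throughout the paper, $M$ is a closed, oriented, simply connected smooth manifold of dimension $2n\geq 6$ which is formal and whose cohomology $H=H^*(M;\QQ)$ is concentrated in even degrees.} Examples are homogeneous spaces of equal rank, and K\"ahler manifolds with vanishing odd Betti numbers, provided they are simply connected and of dimension at least $6$. We write $\chi=\dim H$ for the Euler characteristic. The constraints can be expressed in terms of commutative algebra as follows.

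\begin{definition} \label{def:datum}
A \emph{deformation} of $H$ over a field $\KK\supseteq\QQ$ is a commutative $\KK$-algebra $A$ with a multiplicative filtration $\KK=F_0\subseteq F_1\subseteq\cdots\subseteq F_n=F_{n+1}=\cdots=A$ and an isomorphism of graded algebras
$$\bigoplus_j F_j/F_{j-1}\cong\bigoplus_j H^{2j}\otimes\KK.$$
Let $\int\colon A\to F_n/F_{n-1}=\KK$ be the projection. The pairing $\int ab$ is non-degenerate by Poincar\'e duality, so there is a unique $e\in A$ such that $\int ea$ is the trace of multiplication by $a$, for every $a\in A$.

A \emph{topological datum} is a deformation together with elements $p_i\in F_{2i}$, $i\geq 1$, that lift the Pontryagin classes of $M$ and satisfy
$$\int\HL_i(p_1,\ldots,p_i)=0\quad\text{for } 2i>n.$$
It is a \emph{smooth datum} if, in addition, $p_n=e^2$ and $p_i=0$ for $i>n$. A datum is \emph{reduced} if the ring $A$ is reduced.
\end{definition}

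One should think of a smooth datum as the cohomology of a $\tau_M$-fibration over $\CP^\infty$ that satisfies the two constraints, with the generator of $H^2(\CP^\infty)$ set equal to $1$.

By a \emph{tautological polynomial} we mean a homogeneous rational polynomial $\Xi$ in symbols $\kappa_c$, where $c$ runs through the monomials in $e,p_1,p_2,\ldots$ of degree $>2n$. It can be evaluated on a datum by setting $\kappa_c(A)=\int c$. The \emph{discriminant} $\Delta$ is the coefficient of $t^\chi$ in
$$\exp\Big(\sum_{j\geq 1}(-1)^{j-1}\kappa_{e^{j+1}}\frac{t^j}{j}\Big).$$
By Newton's identities, $\Delta(A)$ is the determinant of multiplication by $e$. It is non-zero exactly when the trace form is non-degenerate, that is, when $A$ is reduced.

A tautological polynomial can also be evaluated on an action of the cyclic group $C_\ell$ on $M$, for every sufficiently large prime $\ell$, with value in $H^*(BC_\ell;\FF_\ell)$. We call an action \emph{isolated} if each fixed point has a neighborhood that is the cone on a free action on a sphere. For smooth actions this just says that the fixed set is finite. The main result is the following.

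\begin{theorem} \label{thm:main}
For a tautological polynomial $\Xi$, the following are equivalent.
\begin{enumerate}
\item The class $\Delta\cdot\Xi$ is nilpotent in $R^*(M)$.
\item $\Xi$ vanishes on every reduced smooth datum over $\CC$.
\item For all but finitely many primes $\ell$, $\Xi$ vanishes on every isolated smooth action of $C_\ell$ on $M$.
\end{enumerate}
The same holds for $\Rtop(M)$, with topological data and topological actions.
\end{theorem}

Thus $R^*(M)[\Delta^{-1}]/\sqrt{0}$ and its topological analog are determined, by explicit equations, by the ring $H$, its orientation and the Pontryagin classes. The heart of the proof is Theorem \ref{thm:realization}, which realizes every reduced datum over a number field by actions on $M$ itself. The case $\Xi=1$ shows that characteristic classes decide the existence of symmetries.

\begin{corollary}
The manifold $M$ admits a smooth $C_\ell$-action with finite fixed set for infinitely many primes $\ell$ if and only if $\Delta$ is not nilpotent in $R^*(M)$, if and only if there is a reduced smooth datum.
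\end{corollary}

We now describe some applications, which are proved in \S\ref{sec:applications}. In the topological category, the discriminant can often be removed. Suppose that $H$ is a complete intersection,
$$H=\QQ[x_1,\ldots,x_r]/(f_1,\ldots,f_r),$$
and choose homogeneous polynomials $b_j$ that form a basis for $H$. Let $U$ be the polynomial ring over $\QQ$ on the indeterminates $g_{ij}$ and $\lambda_{kj}$ in the formulas
$$A_U=U[x_1,\ldots,x_r]\Big/\Big(f_i+\sum_{|b_j|<|f_i|}g_{ij}b_j\Big),\qquad
\HL_k=\HL_k(M)+\sum_{|b_j|<\min(4k,2n)}\lambda_{kj}b_j.$$
Here $\HL_k(M)$ is written in the basis $b_j$. The algebra $A_U$ is free over $U$ on the $b_j$, and $\int$ and $e$ are defined as before.

\begin{theorem} \label{thm:ci}
If $H$ is a complete intersection, then $\kappa_c\mapsto\int c$ identifies $\Rtop(M)/\sqrt{0}$ with the subring of $U$ generated by the elements $\int c$.

If, moreover, the graded ring $H^*(M;\ZZ)$ has finitely many automorphisms and $H$ has no non-zero derivations of negative degree, then $\Rtop(M)$ itself is isomorphic to this subring.
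\end{theorem}

The second statement is a complete calculation for the complex, quaternionic and octonionic projective spaces of dimension at least $6$. For $\CP^n$ one can go beyond tautological classes. Let $\Homeo_\circ(\CP^n)$ be the group of homeomorphisms homotopic to the identity. Following \cite{Berglund}, let $\omega_{fw}$ be the extension of the generator $\omega\in H^2(\CP^n)$ to the total space such that $\pi_!(\omega_{fw}^{n+1})=0$, and define classes $a_i$ and $\HL_{k|j}$ on the base by
\begin{equation} \label{eq:classes}
\omega_{fw}^{n+1}+a_2\omega_{fw}^{n-1}+\cdots+a_{n+1}=0,\qquad \HL_k(T_\pi E)=\sum_{j=0}^n\HL_{k|j}\,\omega_{fw}^j.
\end{equation}

\begin{theorem} \label{thm:block}
Let $n\geq 3$. The classes $a_2,\ldots,a_{n+1}$ and $\HL_{k|j}$, for $k\geq 1$ and $0\leq j<\min(2k,n)$, are algebraically independent in $H^*(B\Homeo_\circ(\CP^n);\QQ)$. The comparison map from block bundles,
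$$H^*(B\tHomeo(\CP^n);\QQ)\to H^*(B\Homeo(\CP^n);\QQ),$$
is injective in all degrees.
\end{theorem}

Turning to smooth bundles, consider $W_g=\#^gS^n\times S^n$. For odd $n$ and $g>1$, Galatius, Grigoriev and Randal-Williams \cite{GGRW} proved that $R^*(W_g)$ has Krull dimension $n-1$. For even $n$, Randal-Williams \cite[Examples 1.4 and 1.5]{RW-stab} proved that the Krull dimension is at least $n$ and does not decrease with $g$. It turns out to be unbounded.

\begin{theorem} \label{thm:wg}
Let $n\geq 4$ be even. For every $g\geq 0$,
$$\Kdim R^*(W_g)\geq\Kdim R^*(W_g)[\Delta^{-1}]=n+g\big\lceil\tfrac{3n}{4}\big\rceil.$$
\end{theorem}

The isometry group of $\CP^n$ detects a quotient of $R^*(\CP^n)$ of Krull dimension $n$, and the kernel is Berglund's ideal of tautological difference classes \cite[\S1]{Berglund}. For $n=2$ this ideal is zero by \cite{Baraglia}. For odd $n\geq 3$ it is far from being nilpotent.

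\begin{theorem} \label{thm:cpn}
Let $n\geq 3$ be odd and set $d=(n+1)(3n+1)/8$. If $M$ is homotopy equivalent to $\CP^n$ and $p_1(M)\neq 0$, for instance if $M=\CP^n$, then
$$d\leq\Kdim R^*(M)<2d.$$
Every smooth manifold homotopy equivalent to $\CP^3$ has $\Kdim R^*(M)=5$.
\end{theorem}

\begin{remark}
Among the infinitely many homotopy $\CP^3$'s, only the standard one admits a non-trivial smooth circle action \cite{Dejter}. So the Krull dimension can be positive in the absence of torus actions. In contrast, Prigge \cite{Prigge} showed that it is zero for almost all manifolds homotopy equivalent to $\mathbb{H}\mathrm{P}^2$.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} does not determine the nilradical of $R^*(M)$, nor those components of its spectrum that lie in the locus $\Delta=0$. For the latter, Proposition \ref{prop:upper} gives an upper bound. We do not know whether it is attained in general.
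\end{remark}

\begin{remark}
The idea of detecting rational classes on $C_\ell$ for infinitely many $\ell$, by way of a finiteness theorem, is due to Galatius and Randal-Williams \cite{GRW}. They used it to prove algebraic independence of the Pontryagin classes of Euclidean bundles, and Lemma \ref{lemma:cone} is their calculation. See \cite{KK} for another approach to these classes. The link between fixed sets and deformations of the cohomology ring goes back to Puppe \cite{Puppe}. L\"offler and Raussen \cite{LR} and Raussen \cite{Raussen} constructed cyclic actions from rational homotopy theoretic input, and cyclic actions on homotopy projective spaces are constructed in \cite{MT,DM}. Theorem \ref{thm:realization} belongs to this line of work. What matters for us is that it covers all reduced data, including those not defined over $\QQ$, and that it prescribes both the diffeomorphism type and the tangent representations. The use of signatures and Reidemeister torsion in \S\ref{sec:smooth} parallels the four-dimensional work of Edmonds and Ewing \cite{EE}.
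\end{remark}

\section{Deformations and characteristic classes}
In this section we collect some properties of data, and we prove the implications $(2)\Rightarrow(1)\Rightarrow(3)$ of Theorem \ref{thm:main}. Formality of $M$ is not used here.

Fix classes $b_1,\ldots,b_\chi\in H^*(M;\ZZ)$, of degrees $2d_j$, that form a basis modulo torsion, with $b_1=1$ and $b_\chi$ the orientation class. Given a deformation, we let $\tilde b_j\in F_{d_j}$ denote lifts of the $b_j$.

\subsection{Weights}

\begin{lemma} \label{lemma:number field}
If a tautological polynomial is non-zero on some smooth (topological) datum, then it is non-zero on a smooth (topological) datum over a number field.
\end{lemma}

\begin{proof}
Choose $m\geq n$ such that the polynomial involves no $p_i$ with $i>m$. The structure constants of $A$ and the coordinates of $p_1,\ldots,p_m$ in the basis $\tilde b_j$ are finitely many unknowns, subject to polynomial equations and one inequation over $\QQ$. Now apply the Nullstellensatz. In the topological case we impose $\int\HL_i=0$ only for $i\leq m$, and afterwards define $p_i$ for $i>m$ by $\HL_i=0$.
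\end{proof}

Let $A$ be a reduced datum over $\KK$. After a finite extension of $\KK$, we have $A=\KK^\chi$. Write $a(i)$ for the $i$th coordinate of $a\in A$. The definition of $e$ gives
\begin{equation} \label{eq:integral}
\int a=\sum_{i=1}^\chi\frac{a(i)}{e(i)}.
\end{equation}
After a further finite extension, there are \emph{weights} $w_{i1},\ldots,w_{in}\in\KK^\times$ such that
$$e(i)=w_{i1}\cdots w_{in},\qquad p_k(i)=\sigma_k(w_{i1}^2,\ldots,w_{in}^2)\quad\text{for } k<n,$$
where $\sigma_k$ is the elementary symmetric polynomial. We then call the datum \emph{split}. For a smooth datum, the second formula holds for all $k$.

\begin{lemma} \label{lemma:weights}
Consider a split smooth datum over a subfield of $\CC$, and let $\Gamma$ be the additive group generated by the weights.
\begin{enumerate}
\item If $\psi$ is a homomorphism from $\Gamma$ to the multiplicative group of a field, and $\psi(w_{ij})\neq 1$ for all $i,j$, then
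$$\sum_{i=1}^\chi\prod_{j=1}^n\frac{\psi(w_{ij})+1}{\psi(w_{ij})-1}=\operatorname{sign}(M).$$
\item Every number occurs an even number of times among the $w_{ij}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The arguments are familiar from circle actions. The number $\int\HL_k$ is $\operatorname{sign}(M)$ if $2k=n$ and zero otherwise. By \eqref{eq:integral}, this says that
$$\sum_i\prod_j\coth(w_{ij}t)=\operatorname{sign}(M).$$
The functions $\exp(2wt)$, $w\in\Gamma$, are linearly independent. Clearing denominators therefore gives an identity in the group ring $\ZZ[\Gamma]$, and (1) follows.

For (2), choose a homomorphism $h\colon\Gamma\to\ZZ$ that is injective on the set consisting of $0$ and the $\pm w_{ij}$. Put $m_{ij}=|h(w_{ij})|$ and $\psi(w)=q^{h(w)}\in\QQ(q)$. Then
$$\sum_i\pm\prod_j\Big(1+\frac{2q^{m_{ij}}}{1-q^{m_{ij}}}\Big)=\operatorname{sign}(M)$$
in $\ZZ[[q]]$. Subtracting the constant term and dividing by $2$, we find that $\sum_{i,j}q^{m_{ij}}/(1-q^{m_{ij}})$ vanishes modulo $2$. If $m$ were the least integer occurring an odd number of times among the $m_{ij}$, then the coefficient of $q^m$ would be odd.
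\end{proof}

\subsection{Data from manifold bundles}
We first state the two constraints on an oriented topological bundle $\pi\colon E\to B$ with closed $2n$-dimensional fibers and connected base.

Let $\mathcal{C}$ be the fiberwise rational cochains of $\pi$. This is a commutative algebra in the symmetric monoidal $\infty$-category of local systems of rational cochain complexes on $B$, and $H^*(B;\mathcal{C})=H^*(E;\QQ)$. Multiplication followed by fiber integration is a perfect pairing on $\mathcal{C}$. Its copairing is the Thom class of the fiberwise diagonal, so that
\begin{equation} \label{eq:euler}
e(T_\pi E)\text{ is the image of the copairing under }\mathcal{C}\otimes\mathcal{C}\to\mathcal{C},
\end{equation}
see \cite[\S3]{HLLRW}. The family signature theorem \cite{RW-sign}, in the form of \cite[\S3.1]{GRW}, states that
\begin{equation} \label{eq:fst}
\kappa_{\HL_k}(\pi)=2^{2k-n}\ch_{2k-n}(\Sign(\pi))\in H^{4k-2n}\big(B;\ZZ[\tfrac{1}{(2k+1)!}]\big).
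\end{equation}
Here $\Sign(\pi)\in K^0(B)$ is the signature of the local system of intersection forms. For the Borel construction of a finite group action, it is the image of the equivariant signature. If $2k>n$, the right hand side is rationally zero when the monodromy is finite. It is always rationally nilpotent, since it is pulled back from an arithmetic group, cf.~\cite[Theorem 2.1]{GGRW}.

\begin{proposition} \label{prop:upper}
A tautological polynomial that vanishes on all smooth data over $\CC$ is nilpotent in $R^*(M)$. The same holds for topological data and $\Rtop(M)$.
\end{proposition}

\begin{proof}
Let $\pi$ be the universal bundle. We will construct a commutative algebra $\OO$ in local systems, with cohomology in non-negative degrees and $H^0(B;\OO)=\QQ$, such that $\OO\otimes\mathcal{C}$ is a free $\OO$-module and the kernel of $H^*(B;\QQ)\to H^*(B;\OO)$ consists of nilpotent elements.

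First we trivialize the monodromy. Let $\mathbf{G}$ be the Zariski closure of the image of $\pi_1(B)$ in $\operatorname{GL}(H)$, and let $\OO_0$ be its coordinate ring, viewed as a local system by left translation. Then $H^0(B;\OO_0)=\QQ$. If $\mathcal{H}^j$ is the local system of fiberwise cohomology, then $\OO_0\otimes\mathcal{H}^j$ is a free $\OO_0$-module. A basis is given by the invariant functions $g\mapsto gb_i$ with $2d_i=j$.

Choose a Levi subgroup $\mathbf{L}\subseteq\mathbf{G}$. The variety $\mathbf{G}/\mathbf{L}$ is an affine space, so its algebraic de Rham complex is a finite resolution of $\QQ$ by local systems. The terms have the form $(\OO_0\otimes V)^{\mathbf{L}}$ with $V$ finite dimensional. As $\mathbf{L}$ is reductive, they are summands of finite sums of copies of $\OO_0$. A class in the kernel of $H^*(B;\QQ)\to H^*(B;\OO_0)$ acts as zero on the cohomology of each term. Hence a power of it acts as zero on $H^*(B;\QQ)$.

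Next we kill classes of odd degree, cf.~\cite{Mathew}. A class $y\in H^{2k+1}(B;\OO)$ with $k\geq 1$ defines an algebra map $\Lambda(y)\to\OO$ from the exterior algebra. Put $\OO'=\OO\otimes_{\Lambda(y)}\QQ$, the derived tensor product. The map $\OO\to\OO'$ kills $y$, and its cofiber lies in degrees $\geq 2$. The augmentation ideal of $\Lambda(y)$ gives a cofiber sequence of $\OO$-modules
$$\OO'[-2k-1]\to\OO\to\OO'.$$
A class $a$ in the kernel of $H^*(B;\OO)\to H^*(B;\OO')$ lifts to the cohomology of the first term, on which it acts as zero. Thus $a^2=0$.

The truncations of $\mathcal{C}$ give a finite filtration of $\OO_0\otimes\mathcal{C}$ whose $j$th quotient is free on generators of degree $2j$. If one stage is free on its generators, then the next extension is classified by a finite matrix of classes of odd degrees $\geq 3$. After killing these classes, the extension splits. Finitely many such steps produce $\OO$.

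Now $R=H^{ev}(B;\OO)$ is a connected graded ring, and $\widehat{A}=H^{ev}(B;\OO\otimes\mathcal{C})$ is a free $R$-module on classes $\hat b_j$ of degree $2d_j$. Restriction to the base point, followed by evaluation at $1\in\mathbf{G}$, identifies the algebra $\widehat{A}/R^{>0}\widehat{A}$ with $H$ and $\hat b_j$ with $b_j$. Fiber integration $\widehat{A}\to R$ is the coefficient of $\hat b_\chi$, for degree reasons. By \eqref{eq:euler}, the Euler class is $\sum_j\hat b_j\hat b_j^\vee$, where $\hat b_j^\vee$ is the dual basis. This means that $\pi_!(ea)=\tr(a)$ for $a\in\widehat{A}$.

If $\Xi(\pi)$ is not nilpotent, then neither is its image in $R$. So there is a ring homomorphism from $R$ to a field $\KK$ that does not kill it. Filter $A=\widehat{A}\otimes_R\KK$ by letting $F_k$ be the span of the $\hat b_j$ with $d_j\leq k$. This is a deformation of $H$, and the Pontryagin classes of $T_\pi E$ make it a datum by \eqref{eq:fst}. The datum is smooth if the bundle is, and $\Xi(A)\neq 0$. Lemma \ref{lemma:number field} gives such a datum over $\CC$.
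\end{proof}

Since $\Delta$ vanishes on non-reduced data, this proves $(2)\Rightarrow(1)$.

\subsection{Tautological classes of cyclic actions} \label{sec:cyclic}
Let $\ell$ be an odd prime, let $\eta\colon C_\ell\to U(1)$ be the standard character, and put $u=c_1(\eta)$. ``Almost all'' will mean all but finitely many.

The Euler class is integral, and $\HL_k$ has a preferred lift to $\ZZ[1/(2k+1)!]$ for topological bundles \cite[\S2.1]{GRW}. So a tautological polynomial defines a characteristic class with $\FF_\ell$-coefficients for almost all $\ell$. By the theorem of Bustamante, Krannich and Kupers \cite[Theorem A]{BKK}, and its variant for homeomorphisms in the same paper, $B\Diff(M)$ and $B\Homeo(M)$ are of finite type for every closed smooth manifold of even dimension $\geq 6$ with finite fundamental group. The same is then true of their finite covers and of the universal bundles over these. Consequently, \emph{an identity between universal classes that holds rationally holds modulo $\ell$ for almost all $\ell$}.

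Consider an isolated action on a closed oriented manifold. For an equivariant cohomology class $y$ and a fixed point $x$, let $y(x)\in H^*(BC_\ell;\FF_\ell)$ be the restriction. The class $e(x)$ is a non-zero multiple of $u^n$, by the Gysin sequence of the free action on the link. The localization theorem \cite[\S3.1]{AP} gives
\begin{equation} \label{eq:localization}
\pi_!(y)=\sum_x\frac{y(x)}{e(x)},
\end{equation}
cf.~\cite[\S4.1]{GRW} for the topological case.

If $\ell>\chi+1$, then every action of $C_\ell$ on $H$ is trivial. An isolated action on $M$ then has $\chi$ fixed points, by the Lefschetz formula, and \eqref{eq:localization} shows that $\Delta=\prod_xe(x)\neq 0$ in the domain $\FF_\ell[u]$. If $(\Delta\Xi)^r=0$ rationally, it follows that $\Xi$ vanishes on all isolated $C_\ell$-actions for almost all $\ell$. This proves $(1)\Rightarrow(3)$.

\section{Realization of reduced data}
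Let $A$ be a split datum over a number field $\KK$, with weights $w_{ij}$ and basis $\tilde b_j$. Let $\mathcal{P}$ be the infinite set of primes that split completely in $\KK$, and choose an embedding $\KK\to\QQ_\ell$ for each $\ell\in\mathcal{P}$. Each element of $\KK$ then has a reduction in $\FF_\ell$ for almost all $\ell\in\mathcal{P}$, which we denote by the same symbol. This section is devoted to the following theorem.

\begin{theorem} \label{thm:realization}
Let $m\geq n$. For almost all $\ell\in\mathcal{P}$ there is an isolated action of $C_\ell$ on $M$, with fixed points $x_1,\ldots,x_\chi$, that has the following properties.
\begin{enumerate}
\item $e(x_i)=e(i)u^n$, and $p_k(x_i)=p_k(i)u^{2k}$ for $k\leq m$.
\item Each $b_j$ extends to a class $\beta_j\in H_{C_\ell}^{2d_j}(M;\FF_\ell)$ with $\beta_j(x_i)=\tilde b_j(i)u^{d_j}$.
\item If the datum is smooth, then the action is smooth, and its tangent representation at $x_i$ is $V_i=\eta^{w_{i1}}\oplus\cdots\oplus\eta^{w_{in}}$.
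\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to prove $(3)\Rightarrow(2)$. Suppose that $\Xi$ is non-zero on a reduced datum. By Lemma \ref{lemma:number field}, applied to $\Delta\Xi$, it is non-zero on a split datum $A$ over a number field. Apply Theorem \ref{thm:realization} with $m$ large. By \eqref{eq:integral} and \eqref{eq:localization}, the value of $\Xi$ on the resulting action is $\Xi(A)u^{|\Xi|/2}$. This is non-zero for almost all $\ell\in\mathcal{P}$.
\end{proof}

We write $G=C_\ell$. We assume from now on that $\ell>\max(\chi+1,2m+1)$, that $H^*(M;\ZZ)$ has no $\ell$-torsion, that the $\tilde b_j(i)$ are $\ell$-adic integers, and that the weights and $\det(\tilde b_j(i))$ are $\ell$-adic units. We use the lens space $B_\ell=S^{2n+5}/G$ as an approximation to $BG$.

\subsection{Rational homotopy theory modulo large primes}
The first step converts points of a Sullivan model into maps out of $B_\ell$. It may be viewed as a non-linear version of \cite[Remark 1.6]{GRW}.

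\begin{lemma} \label{lemma:mod l}
Let $X$ be a simply connected space of finite type, and let $\varphi$ be a morphism of cdgas from its minimal model to $\KK[u]$, where $|u|=2$. There are maps $f_\ell\colon B_\ell\to X$ such that, for almost all $\ell\in\mathcal{P}$, the class $f_\ell^*(y)$ is the reduction of $\varphi(y)$ for every $y\in H^{2j}(X;\ZZ)$ with $0<j\leq n$.
\end{lemma}

\begin{proof}
Since $B_\ell$ has dimension $2n+5$, we may replace $X$ by a finite stage of its Postnikov tower. For a family of spaces or cochain complexes indexed by $\mathcal{P}$, write
$$\rprod T_\ell=\operatorname*{hocolim}_r\prod_{\ell>r}T_\ell.$$
This construction commutes with homotopy groups and with finite homotopy limits. Consider the non-unital $E_\infty$-algebra
$$\mathcal{R}=\rprod\widetilde{C}^*(BC_\ell;\ZZ)\simeq\rprod\widetilde{C}^*(BC_\ell;\ZZ_\ell).$$
It is an algebra over the ring $\rprod\ZZ_\ell$, which contains $\KK$. In particular it is rational. For $j>0$ we have $H^{2j}(\mathcal{R})=\rprod\FF_\ell u^j$, and $\KK$ acts on this by reduction. Pulling back cochains gives a natural map
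$$\Theta_X\colon\rprod\map_*(BC_\ell,X)\to\map_{E_\infty}\big(\widetilde{C}^*(X;\ZZ),\mathcal{R}\big)\simeq\map_{E_\infty}\big(\widetilde{C}^*(X;\QQ),\mathcal{R}\big).$$

We claim that $\Theta_X$ is a weak equivalence. If $X=K(\pi,j)$ with $\pi$ finite, then both sides are contractible. If $X=K(\ZZ,j)$, then $\widetilde{C}^*(X;\QQ)$ is free on the fundamental class. Evaluation on this class identifies both sides with the space of $j$-cocycles of $\mathcal{R}$, compatibly with $\Theta_X$. Finally, both sides turn a principal fibration $X'\to X\to K(\pi,j+1)$ into a homotopy fiber sequence, the right hand side by the Eilenberg-Moore theorem. The claim follows by induction on the Postnikov tower.

The algebra $u\KK[u]$ is the free non-unital $E_\infty$-algebra over $\KK$ on $u$. So there is a $\KK$-linear morphism $u\KK[u]\to\mathcal{R}$ that sends $u$ to $(u)_\ell$. Its composite with $\varphi$ is a point in the target of $\Theta_X$. A preimage is represented by maps $BC_\ell\to X$, which we restrict to $B_\ell$. They have the required effect on any given class $y$ for almost all $\ell$. This suffices, as the cohomology groups in question are finitely generated.
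\end{proof}

\subsection{A fibration over a lens space}

\begin{proposition} \label{prop:fibration}
For almost all $\ell\in\mathcal{P}$ there is a $\tau_M$-fibration
$$M\to Y\to B_\ell,\qquad\zeta\to Y,$$
with trivial monodromy, together with sections $s_1,\ldots,s_\chi$ and classes $\beta_j\in H^{2d_j}(Y;\ZZ)$ extending $b_j$, such that $s_i^*\beta_j=\tilde b_j(i)u^{d_j}$ and $s_i^*\zeta$ is the oriented vector bundle associated to $V_i$.
\end{proposition}

\begin{proof}
Put $T=BSO(2n)\times\prod_{j\geq 2}K(\ZZ,2d_j)$ and let $\xi\colon M\to T$ classify $\tau_M$ and the $b_j$. As in \cite[\S2.3]{Berglund}, the homotopy orbit space
$$B=\map(M,T)_\xi\dquot\aut_\circ(M)$$
carries a fibration $E\to B$ with fiber $M$ and an evaluation map $E\to T$. Here $\aut_\circ(M)$ is the monoid of self-maps homotopic to the identity. Let $E'$ be the homotopy pullback of $E$ and $BU(1)^n$ over $BSO(2n)$. Let $X$ be the universal cover of the $\chi$-fold fiber product of $E'$ over $B$. Its homotopy groups are finitely generated. Over $X$ we have a $\tau_M$-fibration with classes $\beta_j$, sections $s_i$, and splittings of $s_i^*\zeta$ into complex line bundles $\gamma_{i1},\ldots,\gamma_{in}$.

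Since $M$ is a simply connected finite complex, the components of the mapping spaces above commute with rationalization \cite[Chapter II]{HMR}. Hence $X_\QQ$ is obtained by the same construction from the rationalizations of $M$, $T$ and $BU(1)^n$. We use this to define a map into $X_\QQ$.

Consider the graded $\QQ$-algebras
$$S=\QQ\oplus u\KK[u],\qquad A_S=\bigoplus_jS\cdot\tilde b_ju^{d_j}\subseteq A[u].$$
The second is a subalgebra because it is the preimage of $H$ under the projection $\bigoplus_kF_ku^k\to H\otimes\KK$. With zero differentials, both are simply connected cdgas of finite type, so $S\to A_S$ models a fibration $Z'\to Z$ of simply connected rational spaces. As $A_S$ is free over $S$, the fiber is modeled by $A_S\otimes_S\QQ=H$ \cite[\S15]{FHT}. By formality, we may identify the fiber with $M_\QQ$, compatibly with cohomology.

The classes $eu^n$, $p_ku^{2k}$ for $k<n$, and $\tilde b_ju^{d_j}$ lie in $A_S$. They define a map $Z'\to T_\QQ$ that extends $\xi_\QQ$; for the Euler class, note that $\int e=\chi$. The coordinates $a\mapsto a(i)$ give morphisms of $S$-algebras $A_S\to S$, and hence sections of the fibration. Along the $i$th section, the classes $w_{ij}u\in S$ define a lift from $BSO(2n)_\QQ$ to $BU(1)^n_\QQ$.

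Altogether we get a map $Z\to X_\QQ$. It is modeled by a morphism $\varphi$ from the minimal model of $X$ to $S\subseteq\KK[u]$ with
$$\varphi(s_i^*\beta_j)=\tilde b_j(i)u^{d_j},\qquad\varphi(c_1(\gamma_{ij}))=w_{ij}u.$$
Now pull back along the maps of Lemma \ref{lemma:mod l}.
\end{proof}

By the Leray-Hirsch theorem, $H^*(Y;\FF_\ell)$ is free over $H^*(B_\ell;\FF_\ell)$ on the $\beta_j$. Since $\det(\tilde b_j(i))$ is a unit, the sections induce isomorphisms
\begin{equation} \label{eq:high degrees}
H^k(Y;\FF_\ell)\cong\bigoplus_{i=1}^\chi H^k(B_\ell;\FF_\ell),\qquad 2n\leq k\leq 2n+5.
\end{equation}

\subsection{A normal map}
Let $q\colon\widetilde{Y}\to Y$ be the universal cover. It fibers over $S^{2n+5}$, so the inclusion $M\to\widetilde{Y}$ is $(2n+4)$-connected. Let $\Omega_k(Y)$ be the bordism group of closed $k$-manifolds with a map to $Y$ and a stable isomorphism between the tangent bundle and the pullback of $\zeta$. Define $\Omega_k(\widetilde{Y})$ similarly. We need two facts about these groups.

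\begin{itemize}
\item[(a)] The transfer $q^!\colon\Omega_*(Y)\to\Omega_*(\widetilde{Y})$ is an isomorphism after inverting $\ell$.
\item[(b)] For $k\leq 2n$, the fundamental class identifies $\Omega_k(-)_{(\ell)}$ with $H_k(-;\ZZ_{(\ell)})$.
\end{itemize}
For (a), a comparison of Serre spectral sequences shows that $q$ is an isomorphism on homology with $\ZZ[1/\ell]$-coefficients. Hence $q_*$ is an isomorphism on $\Omega_*[1/\ell]$. It follows that $G$ acts trivially on $\Omega_*(\widetilde{Y})[1/\ell]$, so that $q^!q_*=\ell$ there. Fact (b) holds because the first $\ell$-torsion in the stable stems is in degree $2\ell-3>2n$.

The lens space $L_i=S(V_i)/G$ maps to $B_\ell$ by its classifying map, and then to $Y$ by $s_i$. Its stable tangent bundle is associated to $V_i$, so it defines a class in $\Omega_{2n-1}(Y)$. If $\overline{N}$ is a manifold over $(Y,\zeta)$ with boundary $-\coprod_iL_i$, we let $N\to\widetilde{Y}$ be its $G$-cover and put
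$$M'=N\cup\coprod_iD(V_i).$$
This is a closed smooth $G$-manifold with fixed points $x_1,\ldots,x_\chi$. The maps $S(V_i)\to S^{2n+5}$ extend over the discs, and $s_i^*\zeta$ pulls back to the trivial bundle with fiber $V_i$ over $S^{2n+5}$. So $M'$ defines a class in $\Omega_{2n}(\widetilde{Y})$.

The Borel construction of $M'$ is the homotopy pushout of
$$\overline{N}\leftarrow\coprod_iL_i\to\coprod_iBG.$$
Let $\overline{N}^+$ be the same pushout with $B_\ell$ in place of $BG$. It maps to $Y$, and its map to the Borel construction is $(2n+5)$-connected. Thus the $\beta_j$ give equivariant cohomology classes of $M'$ with
\begin{equation} \label{eq:beta}
\beta_j(x_i)=\tilde b_j(i)u^{d_j}.
\end{equation}

\begin{lemma} \label{lemma:normal map}
There is a manifold $\overline{N}$ as above such that $[M']=[M]$ in $\Omega_{2n}(\widetilde{Y})$.
\end{lemma}

\begin{proof}
We first show that $\alpha=\sum_i[L_i]$ is zero. The discs show that $q^!\alpha=0$, so by (a) and (b) it suffices to consider the image of $\alpha$ in $H_{2n-1}(Y;\ZZ_{(\ell)})$. This group is killed by $\ell=q_*q^!$, because $H_{2n-1}(\widetilde{Y})=0$. So it injects into $H_{2n-1}(Y;\FF_\ell)$.

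Let $t\in H^1(B_\ell;\FF_\ell)$ be the class such that $tu^{n-1}$ evaluates to $1$ on $S(\eta^{\oplus n})/G$. Raising coordinates to powers gives a $G$-map $S(\eta^{\oplus n})\to S(V_i)$ whose degree is $e(i)$ modulo $\ell$. Hence $tu^{n-1}$ evaluates to $1/e(i)$ on $L_i$. The classes $tu^{n-1-d_j}\beta_j$ with $d_j<n$ form a basis for $H^{2n-1}(Y;\FF_\ell)$, and by \eqref{eq:integral}
$$\langle tu^{n-1-d_j}\beta_j,\alpha\rangle=\sum_i\frac{\tilde b_j(i)}{e(i)}=\int\tilde b_j=0.$$
Thus $\alpha=0$, and some $\overline{N}$ exists.

By \eqref{eq:localization} and \eqref{eq:beta}, the degree of $M'$ satisfies
$$\langle\beta_\chi,[M']\rangle\equiv\sum_i\frac{\tilde b_\chi(i)}{e(i)}=\int\tilde b_\chi=1\pmod{\ell}.$$
By (a), the cokernel of $q^!\colon\Omega_{2n}(Y)\to\Omega_{2n}(\widetilde{Y})$ is an $\ell$-group. By (b), the degree identifies $\Omega_{2n}(\widetilde{Y})_{(\ell)}$ with $\ZZ_{(\ell)}$, and $q^!q_*[M]$ has degree $\ell$. It follows that $[M]-[M']=q^![Q]$ for a closed manifold $Q$ over $Y$. Replace $\overline{N}$ by $\overline{N}\sqcup Q$.
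\end{proof}

Compressing into the fiber, we obtain a degree one normal map $M'\to M$ which is normally bordant to the identity.

\subsection{The surgery kernel}
The space $Y$ is homotopy equivalent to a finite complex. By surgery in the interior we may therefore assume that $\overline{N}\to Y$ is $n$-connected \cite[Theorem 1.2]{Wall}. Then $M'\to M$ is $n$-connected too. Its only non-zero homology kernel is the free abelian group
$$P=\ker\big(H_n(M')\to H_n(M)\big)\cong\pi_{n+1}(Y,\overline{N}).$$
Elements of $P$ are represented by framed immersed spheres in $\overline{N}$. Their intersections and self-intersections define a $(-1)^n$-quadratic form $(P,\lambda,\mu)$ over $\ZZ[G]$ \cite[Theorems 1.1 and 5.2]{Wall}. This does not require Poincar\'e duality for $Y$. The underlying form over $\ZZ$ is the surgery kernel of $M'\to M$. It is non-singular, so $\lambda$ is non-singular as well, and it represents zero in $L_{2n}(\ZZ)$.

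Let $z=\exp(2\pi i/\ell)$ and $\Lambda=\ZZ[z,1/\ell]$. This ring is flat over $\ZZ[G]$, and tensoring with it kills trivial modules. The group $G$ acts trivially on $H_*(M',N)$ and, since the monodromy of $Y$ is trivial, on $H_*(M')/P$. Hence
\begin{equation} \label{eq:twisted homology}
H_*(\overline{N};\Lambda)=H_*(\overline{N},\partial\overline{N};\Lambda)=P\otimes_{\ZZ[G]}\Lambda,\quad\text{concentrated in degree } n.
\end{equation}

\begin{lemma} \label{lemma:free}
The $\ZZ[G]$-module $P$ is stably free.
\end{lemma}

\begin{proof}
In degrees $\leq 2n+3$, the homology of the $G$-cover of the pair $(Y,\overline{N}^+)$ is that of the pair $(M,M')$, which is $P$ in degree $n+1$. Therefore
$$H_{n+1}(G;P/\ell)\cong H_{2n+2}(Y,\overline{N}^+;\FF_\ell).$$
The right hand side vanishes by \eqref{eq:high degrees}, since $\overline{N}^+$ has the homology of $\coprod_iB_\ell$ in degrees $>2n$. A non-free $\FF_\ell[G]$-module has homology in all degrees, so $P/\ell$ is free. By a theorem of Rim \cite{Rim}, $P$ is projective.

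Also by \cite{Rim}, $\widetilde{K}_0(\ZZ[G])$ is the class group of $\ZZ[z]$. This equals $\widetilde{K}_0(\Lambda)$, because the prime above $\ell$ is principal. By \eqref{eq:twisted homology}, the projective module $P\otimes\Lambda$ is the only homology group of a finite free complex, so its class vanishes.
\end{proof}

After trivial surgeries we may assume that $P$ is free. The form defines a class
$$\theta\in L^h_{2n}(\ZZ[G])$$
whose transfer to $L_{2n}(\ZZ)$ is zero.

\begin{lemma} \label{lemma:finish}
If $\theta=0$, then surgeries in the interior of $\overline{N}$ make $M'\to M$ homotopic to a diffeomorphism.
\end{lemma}

\begin{proof}
After more trivial surgeries, the form is hyperbolic on a free module. Since $n\geq 3$, a basis of a Lagrangian is represented by disjoint framed embedded spheres in $\overline{N}$, and we do surgery on these. Their lifts form a $\ZZ$-basis of a Lagrangian in the surgery kernel of $M'\to M$, so this map becomes a homotopy equivalence. It is still normally bordant to the identity. As $L_{2n+1}(\ZZ)=0$, the bordism can be replaced by an $h$-cobordism, which is a product.
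\end{proof}

\subsection{Smooth actions} \label{sec:smooth}
We use the calculation of the simple Wall groups of cyclic groups of odd order, see \cite[\S13A]{Wall} and \cite{Bak}. Let $\Sign$ denote the multisignature, which takes values in the complex representation ring $R(G)$.
\begin{itemize}
\item[(L1)] An element of $L^s_{2n}(\ZZ[G])$ is zero if its multisignature and its transfer to $L_{2n}(\ZZ)$ are zero.
\item[(L2)] For every $\rho\in R(G)$, there is an element of $L^s_{2n}(\ZZ[G])$ with multisignature $4(\rho+(-1)^n\bar\rho)$.
\end{itemize}

\begin{proposition} \label{prop:obstruction}
If the datum is smooth, then $\theta=0$.
\end{proposition}

\begin{proof}
Let $g\in G$ be non-trivial and put $\psi(w)=\eta(g)^w$, where $w$ is reduced modulo $\ell$. The fixed point formula of Atiyah and Bott \cite[\S6]{AB} and Lemma \ref{lemma:weights}(1) give
$$\Sign(g,M')=\sum_i\prod_j\frac{\psi(w_{ij})+1}{\psi(w_{ij})-1}=\operatorname{sign}(M).$$
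For $g=1$ the outer terms agree by bordism invariance. Now $H_n(M';\RR)$ is the orthogonal sum of $P\otimes\RR$ and the trivial module $H_n(M;\RR)$. Hence $\Sign(\theta)=0$. By (L1), it remains to find a basis for $P$ in which $\lambda$ has trivial Whitehead torsion.

Choose any basis. At each complex character of $G$, the form $\lambda$ has signature zero and is therefore hyperbolic. Let $\delta\in\ZZ[G]^\times$ be $\det\lambda$ divided by the determinant $\pm1$ of the hyperbolic form of the same rank. Then $\delta$ is a positive real number at each character. In particular, its augmentation is $1$. We will show that its image $\delta(z)\in\ZZ[z]$ is a square.

Write $\doteq$ for equality in $\Lambda^\times$ up to a factor $\pm z^k$. By \eqref{eq:twisted homology}, the basis of $P$ defines Reidemeister torsions of $\overline{N}$ and of $(\overline{N},\partial\overline{N})$ in $\Lambda^\times$, up to such factors. Multiplicativity and duality \cite{Milnor-duality,Milnor} give
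$$\tau(\overline{N})\doteq\tau(\partial\overline{N})\,\tau(\overline{N},\partial\overline{N}),\qquad
\tau(\overline{N},\partial\overline{N})\,\tau(\overline{N})^*\doteq\delta(z)^{\pm1},$$
where $*$ is complex conjugation. The determinant in the second formula accounts for the change from the chosen homology basis to its dual. The group $\Lambda^\times$ is generated by $1-z$ and $\ZZ[z]^\times$, and by Kummer's lemma every unit of $\ZZ[z]$ is a power of $z$ times a real unit. So $v^*\doteq v$ for all $v\in\Lambda^\times$, and we obtain
$$\delta(z)^{\pm1}\doteq\tau(\overline{N})^2\,\tau(\partial\overline{N})^{-1}.$$
The formula for the torsion of lens spaces \cite[\S12]{Milnor} gives
$$\tau(\partial\overline{N})^{\pm1}\doteq\prod_{i,j}(z^{r_{ij}}-1),\qquad r_{ij}w_{ij}\equiv1\pmod{\ell}.$$
Since $z^{-r}-1\doteq z^r-1$, Lemma \ref{lemma:weights}(2) shows that this is a square up to a factor $\pm z^k$. Thus $\delta(z)\doteq v^2$ for some $v\in\Lambda^\times$. As $\delta(z)$ is a unit of $\ZZ[z]$, so is $v$, and we may take $v$ to be real. Positivity then forces $\delta(z)=v^2$.

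The ring $\ZZ[G]$ is the pullback of $\ZZ[z]\to\FF_\ell\leftarrow\ZZ$. Since $\delta$ has augmentation $1$, the image of $v$ in $\FF_\ell$ is $\pm1$. So $v$ lifts to a self-conjugate unit of $\ZZ[G]$ whose square is $\delta$. Dividing one basis vector by this unit makes $\delta=1$. Since $SK_1(\ZZ[G])=0$, the Whitehead torsion of $\lambda$ is now trivial.
\end{proof}

Together with Lemma \ref{lemma:finish} and \eqref{eq:beta}, this proves Theorem \ref{thm:realization} for smooth data.

\subsection{Topological actions}
Let $\theta_i\in L^h_{2n}(\ZZ[G])$ be a class whose transfer to $L_{2n}(\ZZ)$ is zero. Wall's realization theorem \cite[Theorem 5.8]{Wall} gives a normal cobordism $\overline{Z}_i$ over $L_i\times[0,1]$, built from $n$-handles, that goes from $L_i$ to a homotopy equivalent manifold and has obstruction $\theta_i$. Attaching it to $\overline{N}$ along $L_i$ adds $\theta_i$ to the kernel form.

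The $G$-cover $Z_i$ has zero surgery obstruction. So it is normally bordant, relative to its boundary, to an $h$-cobordism, which is a product. This identifies the far end of $Z_i$ with the standard sphere, in such a way that inserting $Z_i$ between $N$ and the $i$th disc does not change the normal bordism class of $M'\to M$. We extend the action over the disc by coning, and we again call the cone point $x_i$. The new boundary component still maps to $Y$ through $s_i$, so \eqref{eq:beta} remains valid.

\begin{lemma}[{\cite[\S4.1]{GRW}}] \label{lemma:cone}
We have $e(x_i)=e(V_i)$ and, for $k\leq m$,
$$\HL_k(x_i)=\HL_k(V_i)\pm2^{2k-n}e(V_i)\ch_{2k-n}(\Sign\theta_i),$$
where the sign does not depend on $\theta_i$ and $\ch_j=0$ for $j<0$.
\end{lemma}

\begin{proof}
The Euler classes agree because the two links are related by a $G$-map of degree one. Cap off $Z_i$ by cones at both ends. The result is a closed $G$-manifold with two fixed points, of opposite Euler classes, and with equivariant signature $\pm\Sign\theta_i$. Computing its class $\kappa_{\HL_k}$ by \eqref{eq:fst} and by \eqref{eq:localization} gives the formula.
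\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realization} for topological data]
The Chern character of $(\eta-1)^j$ has leading term $u^j$, and $\ch_j(\bar\rho)=(-1)^j\ch_j(\rho)$. Apply (L2) to linear combinations of the $(\eta-1)^j$ with $j\geq1$. This produces classes $\theta_i$ with $\ch_0(\Sign\theta_i)=0$ and with arbitrary values of $\ch_{2k-n}(\Sign\theta_i)$ for $n<2k\leq2m$. If $n$ is even, their transfers vanish. If $n$ is odd, we arrange this by adding, if necessary, the Kervaire form induced from the trivial group. That form has zero multisignature and non-zero transfer.

For $2k\leq n$ we already have $\HL_k(V_i)=\HL_k(i)u^{2k}$. So by Lemma \ref{lemma:cone} we can choose $\theta_2,\ldots,\theta_\chi$ such that
\begin{equation} \label{eq:prescribed}
\HL_k(x_i)=\HL_k(i)u^{2k}\quad\text{for } k\leq m
\end{equation}
holds for all $i\geq2$. Put $\theta_1=-\theta-\theta_2-\cdots-\theta_\chi$, which also has zero transfer. After attaching all the $\overline{Z}_i$, the kernel form represents zero. The proof of Lemma \ref{lemma:finish} then gives an isolated action on $M$.

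This action is trivial on $H$. By \eqref{eq:fst}, its class $\kappa_{\HL_k}$ is $\operatorname{sign}(M)$ if $2k=n$ and zero for all other $k\leq m$. The same is true of $\int\HL_k$. Comparing \eqref{eq:integral} with \eqref{eq:localization}, we see that \eqref{eq:prescribed} holds for $i=1$ as well. The Pontryagin classes are rational polynomials in the $L$-classes, so (1) follows for almost all $\ell$.
\end{proof}

\section{Calculations and applications} \label{sec:applications}

\subsection{Complete intersections}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
Since $f_1,\ldots,f_r$ is a regular sequence, every homomorphism $U\to\CC$ specializes $A_U$ to a topological datum. Conversely, given a datum over $\CC$, lift the generators $x_i$ to $A$. The polynomials $b_j$ in these lifts form a basis adapted to the filtration. Expanding $f_i$ and $\HL_k$ in this basis shows that the datum is a specialization of $A_U$.

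The polynomial map $(f_1,\ldots,f_r)\colon\CC^r\to\CC^r$ is finite, and its general fiber is reduced. Hence $\Delta$ is non-zero in the domain $U$. If $\Xi$ is zero in $U$, then it is nilpotent in $\Rtop(M)$ by Proposition \ref{prop:upper}. If $\Xi$ is nilpotent in $\Rtop(M)$, then $\Delta\Xi$ vanishes on all data by Theorem \ref{thm:main}, so $\Xi$ is zero in $U$. This proves the first statement.

Under the additional hypotheses, the monodromy of the universal bundle becomes trivial over a finite cover $B$ of $B\Homeo^+(M)$. The rational Serre spectral sequence of the pulled back bundle $E\to B$ collapses, because its first non-zero differential would give a derivation of $H$ of negative degree. So $H^{ev}(E;\QQ)$ is free over $R=H^{ev}(B;\QQ)$. Expanding as above gives a homomorphism $U\to R$ with $H^{ev}(E;\QQ)\cong A_U\otimes_UR$. This isomorphism respects fiber integration, and it respects $e$ and the $\HL_k$ by \eqref{eq:euler} and \eqref{eq:fst}. A tautological polynomial that is zero in $U$ is therefore zero in $R$. By the transfer, it is zero in $\Rtop(M)$.
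\end{proof}

\subsection{Topological bundles of projective spaces}
Every deformation of $\QQ[\omega]/(\omega^{n+1})$ can be written uniquely as
\begin{equation} \label{eq:cpn}
A=\KK[x]/(f),\qquad f=x^{n+1}+a_2x^{n-1}+\cdots+a_{n+1},
\end{equation}
filtered by degree. Here $\int$ is the coefficient of $x^n$, and $e=f'(x)$.

\begin{proof}[Proof of Theorem \ref{thm:block}]
Consider a non-zero homogeneous polynomial in the given classes. Choose rational values of the variables at which it does not vanish and for which $f$ has distinct roots. These values define a reduced topological datum, in which the remaining coefficients of $\HL_k$ are dictated by Definition \ref{def:datum}. Apply Theorem \ref{thm:realization} over a splitting field, with the powers of $x$ as the basis $\tilde b_j$.

We obtain actions and equivariant extensions $\beta$ of $\omega$ with $\beta(x_i)=x(i)u$. The actions are trivial on cohomology, so they take values in $\Homeo_\circ(\CP^n)$. By localization, $\pi_!(\beta^{n+1})=(\int x^{n+1})u=0$. Hence $\beta=\omega_{fw}$ when $\ell$ is large. By \S\ref{sec:cyclic}, the finitely many relevant identities \eqref{eq:classes} hold modulo $\ell$ for almost all $\ell$. Restrict them to the $n+1$ fixed points. Since the $x(i)$ are distinct modulo $\ell$, it follows that the classes $a_i$ and $\HL_{k|j}$ of the action are the chosen values, times powers of $u$. So the polynomial is non-zero modulo infinitely many primes, and hence non-zero rationally.

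The classes are defined for block bundles, since these have an underlying fibration and a stable fiberwise tangent bundle \cite[\S2]{HLLRW}. The rational homotopy groups of $B\aut_\circ(\CP^n)$ have one generator in each of the degrees $4,6,\ldots,2n+2$ \cite[\S4.3]{Berglund}. By the surgery exact sequence, the fiber of $B\tHomeo_\circ(\CP^n)\to B\aut_\circ(\CP^n)$ has finite fundamental group, and its $s$th rational homotopy group is the kernel of
$$\int_{\CP^n}\colon\bigoplus_{k\geq1}H^{4k-s}(\CP^n;\QQ)\to\QQ.$$
This gives one generator of degree $4k-2j$ for each pair with $0\leq j<\min(2k,n)$. All these degrees are even. So the cohomology of the universal cover of $B\tHomeo_\circ(\CP^n)$, which is a finite cover, is a polynomial ring on generators of the same degrees as our classes. As our classes are algebraically independent, a dimension count shows that they generate $H^*(B\tHomeo_\circ(\CP^n);\QQ)$. This ring therefore injects into $H^*(B\Homeo_\circ(\CP^n);\QQ)$. Both groups have index two in the full groups, and the last assertion follows by taking invariants.
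\end{proof}

\subsection{Connected sums of products of spheres}
The ring $R^*(M)$ is finitely generated \cite[Theorem A]{RW}. Smooth data with a chosen basis $\tilde b_j$ form an affine variety over $\QQ$. It is a cone for the scaling action given by the degrees, and the $\kappa_c$ are homogeneous functions on it. By Proposition \ref{prop:upper}, $\Kdim R^*(M)$ is at most the largest transcendence degree over $\QQ$ of the numbers $\kappa_c(A)$, for $A$ a smooth datum over $\CC$. For reduced data we have an equality.

\begin{lemma} \label{lemma:dimension}
If reduced smooth data exist, then $\Kdim R^*(M)[\Delta^{-1}]$ is the largest transcendence degree over $\QQ$ of the weights of a reduced smooth datum over $\CC$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:main}, this is true with the numbers $\kappa_c(A)$ in place of the weights. By \eqref{eq:integral}, these numbers are rational functions of the weights. Conversely, the weights are algebraic over them, because $\kappa_{ep_k^j}(A)=\sum_ip_k(i)^j$.
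\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wg}]
Put $r=\lfloor n/4\rfloor$. The asserted dimension is $r+(g+1)(n-r)$. In every deformation of $H^*(W_g;\QQ)$ over $\CC$, we have
\begin{equation} \label{eq:wg}
F_j=\CC\quad\text{for } j<\tfrac{n}{2},\qquad F_j=\ker{\textstyle\int}\quad\text{for } \tfrac{n}{2}\leq j<n.
\end{equation}
Since the Pontryagin classes of $W_g$ vanish, the lifting condition on $p_k$ is $p_k\in F_{2k-1}$. For $k\leq r$ this says that $p_k$ is a scalar. For $k>r$ it is satisfied whenever $\int p_k=0$.

For the lower bound, let $A=\CC^{2g+2}$ and divide the coordinates into $g+1$ pairs $\{i,i'\}$. Choose $e$ with $e(i')=-e(i)\neq0$. Define $\int$ by \eqref{eq:integral} and the filtration by \eqref{eq:wg}. Then $\int1=0$, and the induced form on $\ker(\int)/\CC$ is non-degenerate of rank $2g$. All such forms over $\CC$ are isomorphic, so $A$ is a deformation of $H$. Choose scalars $p_1,\ldots,p_r$ and elements $p_{r+1},\ldots,p_{n-1}$ with $p_k(i')=p_k(i)$, and put $p_n=e^2$. Every polynomial in the $p_k$ has integral zero, so this is a reduced smooth datum. We have made $r+(g+1)(n-r)$ choices of complex numbers, and they can be taken algebraically independent.

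For the upper bound, consider any reduced smooth datum. By Lemma \ref{lemma:weights}(2), the numbers $w_{ij}^2$ can be matched in equal pairs. We view the pairs as the $n(g+1)$ edges of a graph, possibly with loops, on the vertices $1,\ldots,2g+2$. Each edge $\epsilon$ is labeled by the common value $y_\epsilon$. Since $p_1,\ldots,p_r$ are scalars, there are numbers $c_1,\ldots,c_r$ such that at every vertex
$$\sum_\epsilon m_\epsilon y_\epsilon^k=c_k\quad\text{for } k=1,\ldots,r.$$
The sum is over the edges at the vertex, and $m_\epsilon$ is $2$ for a loop and $1$ otherwise.

Order the edges. Each vertex meets at least $n/2\geq r$ edges; mark the last $r$ of them. Regard the equations at the vertex as equations in the labels of these $r$ edges. They have finitely many solutions, because the associated homogeneous system has only the zero solution, by the Vandermonde determinant and positivity of the $m_\epsilon$. So each marked label is algebraic over the $c_k$ and the earlier labels. By induction, all labels are algebraic over the $c_k$ and the unmarked labels. An edge is marked at most twice, so at least $r(g+1)$ edges are marked. The transcendence degree is therefore at most $r+(g+1)(n-r)$.
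\end{proof}

\subsection{Smooth bundles of projective spaces}

\begin{proof}[Proof of Theorem \ref{thm:cpn}]
Write $n=2s+1$ and $p_1(M)=\alpha\omega^2$, where $\alpha\neq0$. A smooth datum consists of $f$ as in \eqref{eq:cpn} and polynomials $p_1,\ldots,p_{n-1}$ in $x$. The polynomial $p_k$ has degree at most $\min(2k,n)$, and its coefficient of $x^{2k}$ is prescribed if $2k\leq n$. The number of free coefficients is
$$n+\sum_{k=1}^{n-1}\min(2k,n+1)=2d-1,$$
which gives the upper bound.

Call a choice of coefficients \emph{even} if $f$ and all the $p_k$ are even polynomials. Then $p_n=f'(x)^2$ is even too. Since $n$ is odd, $\int$ vanishes on even polynomials. So every even choice is a smooth datum. The number of free coefficients is now
$$(s+1)+\sum_{k=1}^{2s}\min(k,s+1)=\tfrac12(s+1)(3s+2)=d.$$
Take them algebraically independent, and write $f=\prod_{i=0}^s(x^2-y_i)$. The datum is reduced. At a square root of $y_i$, the value of $p_1$ is $\alpha y_i$ plus a constant, and the value of $e^2$ is $4y_i\prod_{j\neq i}(y_i-y_j)^2$. Hence the field generated by the weights contains the differences $y_i-y_j$, and then the $y_i$. By interpolation it contains all the coefficients. Lemma \ref{lemma:dimension} gives the lower bound.

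Now let $n=3$. For every homotopy $\CP^3$ we have $\alpha\equiv4\pmod{24}$ \cite{Wall6}, so $\alpha\neq0$, and $d=5$. We must show that the numbers $\kappa_c(A)$ have transcendence degree at most $5$ for each smooth datum
$$f=x^4+a_2x^2+a_3x+a_4,\quad p_1=\alpha x^2+\alpha_1x+\alpha_0,\quad p_2=c_3x^3+c_2x^2+c_1x+c_0.$$

Suppose that the datum is reduced and that the transcendence degree exceeds $5$. By Lemma \ref{lemma:weights}(2), the twelve weights then consist, up to sign, of six algebraically independent numbers. Apply Lemma \ref{lemma:weights}(1) with a generic $\psi$. It says that four signed monomials in six independent variables add up to zero, so they cancel in pairs. After renumbering, $p_k(1)=p_k(2)$ and $p_k(3)=p_k(4)$ for all $k$. Since $p_1$ is quadratic, $x(1)+x(2)=x(3)+x(4)$, and both sides vanish because the roots of $f$ add up to zero. It follows that $f$, $p_1$ and $p_2$ are even. But then the datum depends on five parameters, a contradiction.

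The non-reduced smooth data form a closed weighted cone in $\CC^9$. To see that its dimension is at most $5$, it suffices to show that it meets the subspace
$$a_2=a_4=\alpha_0=c_0=c_2=0$$
only in the origin. On this subspace $f=x^4+a_3x$, which has a repeated root only if $a_3=0$. So $x^4=0$ and $p_3=e^2=0$. Then $\int\HL_6$ is $c_1^3$ times the coefficient of $p_2^3$ in $\HL_6$. All coefficients of the $L$-polynomials are non-zero \cite{BB}, so $c_1=0$. Next, $945\int\HL_3=2\alpha_1^3$ gives $\alpha_1=0$. Finally, $45\int\HL_2=7c_3$ gives $c_3=0$.
\end{proof}

\end{document}
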